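\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\step}[1]{\par\smallskip\noindent$\bullet$ \emph{#1}\par\noindent}
\newcommand{\restate}[2]{\par\medskip\noindent\textbf{#1} \emph{#2}\par\medskip}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\B}{\mathcal B}
\newcommand{\Q}{\mathcal Q}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\car}{\mathfrak c}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Res}{Res}
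\DeclareMathOperator{\dlog}{dlog}
\title{Rationally connected varieties and the Picard functor}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Introduction}

A line bundle on projective space is determined by its degree, whatever the
ground field. Reduction modulo a prime $p$ therefore leaves the Picard group of
$\PP^n$ unchanged. Other varieties behave differently, even when they have good
reduction: new divisors may appear, old line bundles may acquire $p$-th roots,
and the Picard scheme may become non-reduced.

We prove that none of this happens to a rationally connected variety. There is
no restriction on its dimension, on $p$, or on the ramification of the base.

\subsection*{The Picard functor}

Grothendieck's point of view is to study the Picard groups of all the fibres of
$X\to S$ through one object, the functor $\Pic_{X/S}$ (see \cite{Kl}). Two groups
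govern its infinitesimal behaviour along a fibre $X_0$. The tangent space is
$H^1(X_0,\OO)$, and the obstructions lie in $H^2(X_0,\OO)$. Brochard
\cite[3.2.5 and 3.4.1]{Br} established this deformation theory, together with
representability, for algebraic stacks. His first example recovers
$\Pic_{\PP^n/\Z}=\Z$ from a cohomological vanishing.

To treat a family in this way one has to know these two groups. In
characteristic zero, Hodge theory makes their dimensions constant. In mixed
characteristic they can jump. When the absolute ramification index is less than
$p-1$, Raynaud \cite{Ra} proved that $\Pic^\tau_{X/S}$ is flat for $X$ smooth and
proper. He also showed that flatness can fail without this bound.

\subsection*{Rationally connected varieties}

A smooth projective complex variety is rationally connected if two general points
lie on a rational curve. Unirational varieties have this property, and so do Fano
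varieties, by the theorem of Campana and Koll\'ar--Miyaoka--Mori (see
\cite[V.2]{Ko}). Such a variety satisfies $H^i(\OO)=0$ for all $i>0$, by Hodge
symmetry.

This argument has no counterpart in characteristic $p$. Esnault \cite{Es} proved
the vanishing of Witt vector cohomology modulo torsion for rationally chain
connected varieties, and Gounelas \cite{Go} proved $H^1(\OO)=0$ for
\emph{separably} rationally connected ones. On the other hand, Waldron and
Witaszek \cite{WW} recently found a smooth Fano fourfold in characteristic $2$
with $H^1(\OO)\neq0$.

\subsection*{What survives reduction modulo $p$?}

Let $X_0$ be a smooth reduction of a rationally connected variety. It is
rationally chain connected, but specialization does not preserve the freeness of
rational curves, so the usual deformation arguments are not available on $X_0$.
The decomposition of the diagonal \cite{BS} holds only after multiplication by an
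integer, which $p$ may divide. Gounelas and Javanpeykar \cite{GJ} proved that the
\emph{rank} of the Picard group is constant in families of Fano varieties, and
investigated the constancy of the index. The remaining difficulty is $p$-primary
and infinitesimal, and concerns precisely the two groups above.

\subsection*{Plan of the paper and main results}

\restate{Theorem \ref{main}.}{Let $X$ be smooth and projective over a discrete
valuation ring of mixed characteristic, with special fibre $X_0$. If the
geometric generic fibre is rationally connected, then
\[H^1(X_0,\OO)=H^2(X_0,\OO)=H^0(X_0,\Omega^1)=0.\]}

It follows that the Picard scheme is \'etale and that specialization is an
isomorphism on geometric Picard groups (\ref{picard}). The main point is the
vanishing of $H^2$. We do not know whether $H^i(X_0,\OO)$ vanishes for $i\geq3$,
except in small dimension (\ref{small}).

\subsubsection*{Curves in characteristic zero}
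Section 1 shows that every map from a curve of genus at least two to a complex
rationally connected variety can be deformed to a constant map, if rational tails
may be added and removed. The tools are the combs of Koll\'ar--Miyaoka--Mori, in
the form given by Graber, Harris and Starr \cite{GHS}. Deformation after adding
teeth, and its behaviour in families, were studied by Koll\'ar \cite{Ko2} and by
Koll\'ar and Tian \cite{KT}. We combine these ideas with the simple connectedness
of the stack $\Mbar_g$.

\subsubsection*{Frobenius on $H^2(\OO)$}
Every class in $H^2(\OO)$ vanishes on curves. If Frobenius kills it, however, it
comes from an $\alpha_p$-gerbe, and such a gerbe can be non-trivial on a
non-ordinary curve. Section 2 shows that there are enough of these curves.

\restate{Theorem \ref{frob}.}{Let $Y$ be a smooth projective variety over an
algebraically closed field $k$ of characteristic $p$. Suppose that
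$A_0(Y_{k(\Gamma)})=0$ for every curve $\Gamma$. Then
$H^0(Y,\Omega^1)=H^1(Y,\OO)=0$, and Frobenius is bijective on $H^2(Y,\OO)$.}

Using zero-cycles to control differential forms in characteristic $p$ follows
Totaro \cite{To}. The auxiliary curve in the proof is modelled on those of Tango
\cite{Ta}.

\subsubsection*{Specialization}
Section 3 applies this theorem to $X_0$. It then shows that Frobenius is also
nilpotent on $H^2(X_0,\OO)$, by studying $\Z/p$-gerbes along a curve with
supersingular reduction.

\subsubsection*{Some applications}
Section 4 treats Picard schemes in families, liftings of Fano varieties and
numerically flat bundles. Three elementary lemmas on differential forms are
collected in an appendix.

\subsection*{Conventions}
Varieties are connected. A \emph{curve} is smooth, projective and connected over
an algebraically closed field. A \emph{nodal curve} is reduced and projective
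with at worst ordinary double points. We write $A_0$ for the degree zero part of
$\CH_0$.

In characteristic $p$, Frobenius is denoted by $F$ and the Cartier operator by
$\car$. On a smooth variety we put $\B=\OO/\OO^p$ and $\Q=\Omega^1/d\OO$, so that
the sequences
\[0\to\OO\xrightarrow{F}\OO\to\B\to0,\qquad
0\to\B\xrightarrow{d}\Omega^1\to\Q\to0\]
are exact.

\section{Curves in characteristic zero}

In this section $X$ is a smooth projective rationally connected complex variety
of dimension at least $3$. Neighbourhoods refer to the classical topology.

\subsection{Combs}

A \emph{tooth} is a smooth rational curve $R\subset X$ such that $T_X|_R$ is
ample. Through any point of $X$ there is a tooth whose tangent direction avoids a
given hyperplane \cite[IV.3.9 and II.3.14]{Ko}. A tooth can be deformed so as to
follow any small motion of one of its points.

Let $f:C\to X$ be a map from a connected nodal curve. Choose distinct smooth
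points $x_j\in C$ and teeth $R_j\ni f(x_j)$. The \emph{comb}
\[C^+=\operatorname{graph}(f)\cup\bigcup_j\{x_j\}\times R_j\]
is nodal and regularly embedded in $C\times X$. Let $N$ be its normal bundle. We
call the comb \emph{unobstructed} if $H^1(C^+,N)=0$.

\begin{lem}[{cf.\ \cite[\S2]{GHS}}]\label{comb}
Let $x$ be a smooth point of $C$. One can choose teeth, attached in any given
dense open subset of $C\setminus\{x\}$, such that $H^1(C^+,N(-x))=0$. This
vanishing, and unobstructedness, persist when further teeth are attached.
\end{lem}

\begin{proof}
Each $N|_{R_j}$ is globally generated, so $H^1$ may be computed on $C$. The bundle
$N|_C$ is obtained from $f^*T_X$ by allowing a simple pole at $x_j$ in the
direction of $R_j$. By duality, $H^1(C,N|_C(-x))^\vee$ consists of the sections of
$\omega_C(x)\otimes f^*\Omega^1_X$ which annihilate all these directions. As long
as this space is non-zero, a suitable new tooth lowers its dimension. The same
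description holds without the twist by $x$.
\end{proof}

\subsection{Deformation classes}

Fix $g\geq2$. We treat two situations at once.
\begin{itemize}
\item[(I)] $M=\Mbar_g$, and $Z$ is the stack of all stable maps of genus $g$ to
$X$.
\item[(II)] $M=\M_g$, and we are given a $\Z/p$-gerbe $\G$ on $X$ whose pull-back
to every curve is neutral. Then $Z$ classifies stable maps $f:C\to X$ such that
the stabilization of $C$ is smooth, together with an isomorphism class of sections
of $f^*\G$.
\end{itemize}
In (II), if $\Gamma$ is the stabilization of $C$, these classes of sections form
a torsor under $H^1(\Gamma,\Z/p)$, and rational tails do not affect it. In both
cases $Z$ is a countable disjoint union of stacks $Z_\beta$ which are proper over
$M$. A point of the fibre $Z_\Gamma$ includes an identification of the stabilized
domain with $\Gamma$.

Given a one-pointed stable map, we may either forget the point or glue to it a
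one-pointed stable map of genus zero. We say that the second result is obtained
from the first by \emph{attaching a tail}. The tail need not be free.

\begin{defi}
Let $\Pi(\Gamma)$ be the set of connected components of $Z_\Gamma$, modulo the
equivalence relation generated by attaching tails.
\end{defi}

\begin{prop}\label{cover}
The sets $\Pi(\Gamma)$ are the fibres of a topological covering $\Pi$ of the stack
$M$, and the map $Z\to\Pi$ is continuous.
\end{prop}

\begin{proof}
We work over a connected variety $B$ which is \'etale over $M$. The topology to be
defined is local on $B$, and so descends to $M$. A germ of set-theoretic section of
$\Pi\to B$ is \emph{adapted} to $z\in Z$ if it gives the class of every point of
$Z$ close to $z$.

\step{Existence of adapted germs.}
Let $z=(C,f)$ lie over $b$. Choose an unobstructed comb $C^+$, defining a point
$z^+$, and a miniversal deformation $\mathcal C\to\Delta$ of $C$. The relative
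Hilbert scheme of $\mathcal C\times X$ is smooth over $\Delta$ at $C^+$.

In suitable coordinates, the stabilization map $\Delta\to B$ is a product of
projections and of maps $(t_1,\dots,t_n)\mapsto t_1\cdots t_n$. Hence $C^+$ has
arbitrarily small polydisc neighbourhoods $P$ in the Hilbert scheme such that
$P\to B$ is open with connected fibres. The resulting map $P\to Z$ sends each fibre
into a single class. It therefore defines a section $s$ of $\Pi$ near $b$. The teeth
can be carried along any small deformation of $z$, so $s$ is adapted to $z$.

\step{The germ depends only on the class of $z$.}
We use the following immediate observation.
\begin{quote}
$(*)$ Let $P'\to B$ be open, let $0\in P'$, and let $u,u':P'\to Z$ be continuous
maps over $B$ with pointwise equivalent values. Then any germ adapted to $u(0)$
equals any germ adapted to $u'(0)$.
\end{quote}
Taking $u=u'$, we see that a point coming from $P$ has exactly one adapted germ,
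namely that of $s$. Further teeth attached to $z^+$ extend along $P$, so they do
not change this germ. Any two systems of teeth can be compared with a third one,
attached at other points. We thus obtain a germ $s_z$ independent of all choices.

For $z'$ near $z$, the germ $s_{z'}$ is again that of $s$. In particular $s_z$ is
constant on each connected component of $Z_b$. All this applies equally when $f$ is
not stable. The map underlying a one-pointed stable map is a limit of copies of its
stabilization, and so has the same germ.

Now let a tail be attached at a smooth point $x$ of $C$. Choose $C^+$ with
$H^1(N(-x))=0$, and extend $x$ to a section $x(\delta)$ of $\mathcal C\to\Delta$.
The members of $P$ passing through $(x(\delta),f(x))$ form a subspace $P'$ which is
smooth over $\Delta$. To all of them we can attach the given tail, and then the
further teeth needed to obtain an unobstructed comb. By $(*)$, attaching the tail
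does not change $s_z$.

Consequently two sections $s$ which meet at a point agree near it. They form a
basis of a topology for which $\Pi\to B$ is a local homeomorphism and $Z\to\Pi$ is
continuous.

\step{The space $\Pi$ is Hausdorff.}
Let $S_\beta\to B$ be the finite part of the Stein factorization of $Z_\beta\to B$.
Attaching tails is given by countably many proper correspondences. Our equivalence
relation is therefore a countable union of Zariski closed subsets of the schemes
$S_\beta\times_BS_{\beta'}$.

A basic section over a connected open set $U$ lifts to a continuous map
$U\to S_\beta$. This lift is holomorphic on the connected dense open subset
$U^\circ$ where the curves are smooth. Suppose that two basic sections over $U$
agree on a non-empty open set. By Baire's theorem, the inverse image of one of the
closed subsets above has non-empty interior in $U^\circ$. It is analytic there and
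closed in $U$, so it equals $U$. Thus the two sections coincide.

\step{The map $\Pi\to B$ is a covering.}
Every class is represented by a point of the form $z^+$, hence by a point of an
irreducible component $S'$ of some $S_\beta$ which dominates $B$. The finite map
$S'\to B$ is open, since $B$ is smooth. The image of $S'$ in $\Pi$ is therefore
open, closed and proper over $B$, so it is a finite covering of $B$. These images
exhaust $\Pi$.
\end{proof}

\subsection{Zero-cycles and gerbes}

\begin{thm}\label{point}
In situation \textup{(I)}, the set $\Pi(\Gamma)$ has one element for every curve
$\Gamma$ of genus $g\geq2$.
\end{thm}

\begin{proof}
After removing tails, every class is represented by a map $f:\Gamma\to X$. Glue two
copies of $\Gamma$ at a point $x$, to obtain a stable curve $\Gamma\vee\Gamma$ of
genus $2g$.

Restriction to the first copy induces a map $\Pi(\Gamma\vee\Gamma)\to\Pi(\Gamma)$.
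Indeed, a family in $Z_{\Gamma\vee\Gamma}$ parametrized by a curve $T$ restricts to
a rational map $\Gamma\times T\dashrightarrow X$, defined at the generic point of
every fibre. After a finite cover of $T$, stable reduction turns it into a family in
$Z_\Gamma$. Its members are the given restrictions with tails attached.

The stack $\Mbar_{2g}$ is simply connected: the mapping class group is generated by
Dehn twists, which are loops around boundary divisors. By Proposition \ref{cover},
the automorphism exchanging the two copies acts trivially on
$\Pi(\Gamma\vee\Gamma)$. Apply this to the map equal to $f$ on the first copy and to
the constant $f(x)$ on the second. On restricting, we find that $f$ is equivalent to
a constant map. All constant maps are equivalent.
\end{proof}

\begin{cor}\label{zero}
If $L/\C$ has transcendence degree one, then $A_0(X_L)=0$.
\end{cor}

\begin{proof}
Fix $x_0\in X(\C)$. By passing to limits and taking norms, it suffices to prove
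$[f]=[x_0]$ in $\CH_0(X_{\C(\Gamma)})$ for every map $f:\Gamma\to X$ from a curve.
Using covers of degrees $2$ and $3$, we may assume that $\Gamma$ has genus at least
two.

By Theorem \ref{point}, the class $[f]-[x_0]$ lies in the image of the group of
algebraically trivial one-cycles on $\Gamma\times X$. This image is divisible. It is
also killed by a fixed integer, by the decomposition of the diagonal \cite{BS}.
Hence it is zero.
\end{proof}

\begin{cor}\label{gerbe}
In situation \textup{(II)}, suppose that for every $g\geq2$ there is a curve
$\Gamma$ of genus $g$ such that $H^1(\Gamma,\Z/p)$ acts freely on $\Pi(\Gamma)$. Then
$\G$ is neutral.
\end{cor}

\begin{proof}
The local system of the groups $H^1(\Gamma,\Z/p)$ acts continuously on the covering
$\Pi$. The action on fibres is transitive by Theorem \ref{point}. It is free at one
point, hence everywhere. So $\Pi$ is a torsor over $\M_g$. It is trivial, because a
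point of $\G$ gives a section of $Z\to\M_g$ by constant maps. Therefore, for any
family of curves of genus $g$ mapping to $X$, the torsor of fibrewise sections of
$\G$ is trivial.

Let $S\subset X$ be a smooth complete intersection surface. Let
$\pi:\widetilde S\to\PP^1$ be a Lefschetz pencil on $S$ with irreducible fibres of
genus at least two, and $T\subset\PP^1$ a non-empty affine open set over which $\pi$
is smooth. The class of $\G$ on $\pi^{-1}(T)$ has zero image in
$H^0(T,R^2\pi_*\Z/p)$. Its image in $H^1(T,R^1\pi_*\Z/p)$ is the torsor just
considered, and $H^2(T,\Z/p)=0$. So this class vanishes.

On $\widetilde S$ the class of $\G$ is thus a multiple of the class of a fibre.
Evaluation on an exceptional curve shows that the multiple is zero. Finally,
$H^2(X,\Z/p)$ injects into $H^2(\widetilde S,\Z/p)$ by the Lefschetz hyperplane
theorem.
\end{proof}

\section{Frobenius on $H^2(\OO)$}

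In this section $k$ is algebraically closed of characteristic $p>0$.

\subsection{Classes which vanish on curves}

\begin{prop}\label{curves}
Let $Y$ be a smooth projective variety over $k$, and $\Gamma$ a curve such that
$A_0(Y_{k(\Gamma)})=0$. For every $f:\Gamma\to Y$, the pull-back $f^*$ is zero on
\[H^0(Y,\Omega^1),\qquad H^1(Y,\OO),\qquad H^0(Y,\Q),\qquad H^1(Y,\B).\]
\end{prop}

\begin{proof}
Given a class $y$ in one of these four groups, take a class $u$ in, respectively,
\[H^1(\Gamma,\OO),\qquad H^0(\Gamma,\Omega^1),\qquad H^1(\Gamma,\OO^p),\qquad
H^0(\Gamma,\B).\]
Their external product is a class $\gamma\in H^1(\Gamma\times Y,\Q)$. In the last
case we use the product $\B\times\B\to\Q$, $(a,b)\mapsto a\,db$.

The degree of $\gamma$, in the sense of Lemma \ref{degree}, is zero on curves
contained in a fibre of either projection. By hypothesis and the localization
sequence, the graph of $f$ is rationally equivalent to a combination of such curves.
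Hence $\deg(u\cup f^*y)=0$ for all $u$.

These four pairings on $\Gamma$ are non-degenerate by Serre duality. For the last
two, note that $\car$ identifies $\Q$ with $\omega_\Gamma$, and that
$(a,b)\mapsto\car(a\,db)$ is a perfect $\omega_\Gamma$-valued pairing on
$F_*\OO/\OO$.
\end{proof}

\subsection{The case of surfaces}

\begin{prop}\label{surface}
Let $S$ be a smooth projective surface over $k$ with
$H^1(S,\OO)=H^0(S,\Omega^1)=0$. If $\alpha\in H^1(S,\B)$ pulls back to zero on every
curve, then $d\alpha=0$ in $H^1(S,\Omega^1)$.
\end{prop}

\begin{proof}
Write $\omega=\Omega^2_S$. The connecting map $\partial:H^1(S,\B)\to H^2(S,\OO)$ is
injective. Put $a=\partial\alpha$.

Let $D$ be a reduced divisor and let $D\leq E\leq pD$. The maps
$F:\OO(-D)\to\OO(-E)$ and $\car:\omega(E)\to\omega(D)$ are adjoint for Serre duality:
$\langle F\xi,\tau\rangle=\langle\xi,\car\tau\rangle^p$. Let $\B(D,E)$ be the
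cokernel of the first map. Then
\begin{equation}\label{orth}
\bigl(\car H^0(\omega(E))\bigr)^\perp=\partial H^1(\B(D,E))
\quad\text{in }H^2(\OO(-D)).
\end{equation}
There is an exact sequence
\begin{equation}\label{seq}
0\to\B(D,E)\to\B\to\OO_E/\OO_E^p\to0.
\end{equation}
If $D$ is nodal, with normalization $\nu:\widetilde D\to D$, then Frobenius is
bijective on $\nu_*\OO/\OO$, and so
\begin{equation}\label{nodal}
\OO_D/\OO_D^p=\nu_*\B_{\widetilde D}.
\end{equation}

\step{Step 1. If $D$ is nodal, $\tau\in H^0(\omega(D))$ and $\car\tau$ has no poles,
then $\langle a,\car\tau\rangle=0$.}
By the hypothesis, \eqref{seq} and \eqref{nodal}, the class $\alpha$ comes from some
$\beta\in H^1(\B(D,D))$. Then $\partial\beta$ lifts $a$, and it is orthogonal to
$\car\tau$ by \eqref{orth}.

\step{Step 2. An exact $2$-form with a simple pole.}
Fix a projective embedding of $S$, and let $h$ be the genus of a hyperplane section.
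Put $\mathcal L=\OO(m)$, with $m$ so large that every $\Gamma\in|\mathcal L^{2p}|$
satisfies
\begin{equation}\label{large}
H^1(\Omega^1_S(-\Gamma))=0,\qquad H^0(\Omega^1_S|_\Gamma)=0,\qquad
\deg\Gamma>2h-2.
\end{equation}
The second condition follows from the first and from $H^0(\Omega^1_S)=0$.

Sections of powers of $\mathcal L^p$ have well-defined differentials. Choose
$u_1,u_2\in H^0(\mathcal L)$ with finitely many common zeros. The differentials of
global sections generate $\Omega^1\otimes\mathcal L^p$. So for general
$b_1,b_2\in H^0(\mathcal L^p)$, the section $u_1^p\,db_1+u_2^p\,db_2$ has finitely
many zeros and $db_1\wedge db_2\neq0$. For general $v\in H^0(\mathcal L^2)$, the
section
\[e_1=u_1^pb_1+u_2^pb_2+v^p\]
vanishes at none of these zeros, and on no component of the divisor of
$db_1\wedge db_2$. It therefore defines a smooth curve $\Gamma$. The form
\[\sigma=\frac{db_1\wedge db_2}{e_1}
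=d\bigl(b_1/u_2^p\bigr)\wedge\dlog\bigl(e_1/u_2^{2p}\bigr)\]
belongs to $H^0(\omega(\Gamma))$ and is exact, so $\car\sigma=0$. Its residue
$\eta\in H^0(\omega_\Gamma)$ is non-zero. Let $\Sigma$ be the divisor of $\eta$.

\step{Step 3. Adding hyperplane sections.}
Choose general hyperplane sections $H_0,\dots,H_r$, with equations $h_i$. They avoid
$\Sigma$, and $D=\Gamma+\sum H_i$ is nodal. For $r$ large we have
$H^1(\OO(r+1))=0$, and the forms $\dlog(h_i/h_0)$ span $\omega_\Gamma|_\Sigma$ by
Lemma \ref{jets}. Put
\[E=D+\Gamma,\qquad V=\car H^0(\omega(E))\subset H^0(\omega(D)).\]
We claim that
\begin{equation}\label{image}
V=\car\bigl(H^0(\omega(D))+\sigma\cdot H^0(\OO(D))\bigr).
\end{equation}
Take $\psi\in H^0(\OO(\Gamma))$ generating $\OO(\Gamma)$ along $\Sigma$. The exact
forms $d\psi\wedge\dlog(h_i/h_0)$ lie in $H^0(\omega(E))$. Their images in
$\omega(E)|_\Gamma=\omega_\Gamma(D)$ are $\pm\psi\dlog(h_i/h_0)$.

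Given $\tau\in H^0(\omega(E))$, we may therefore arrange, without changing
$\car\tau$, that its image in $\omega_\Gamma(D)$ vanishes on $\Sigma$. This image is
then $\eta\varphi$ with $\varphi\in H^0(\OO_\Gamma(D))$. As $H^1(\OO(r+1))=0$, the
section $\varphi$ extends to $S$. Then $\tau-\sigma\varphi$ lies in
$H^0(\omega(D))$, which proves \eqref{image}.

\step{Step 4. We have $V+H^0(\omega)=H^0(\omega(D))$.}
Let $\xi\in H^2(\OO(-D))$ be orthogonal to the left side. By \eqref{orth},
$\xi=\partial\beta$ with $\beta\in H^1(\B(D,E))$. The image of $\xi$ in $H^2(\OO)$ is
zero, hence so is that of $\beta$ in $H^1(\B)$. By \eqref{seq}, $\beta$ is the
boundary of a section $q$ of $\OO_E/\OO_E^p$.

Since $E\geq2\Gamma$, the differential $dq$ defines a section of
$\Omega^1_S|_\Gamma$, which is zero by \eqref{large}. On $H_i$ it defines a regular
$1$-form vanishing at the $\deg\Gamma$ points of $H_i\cap\Gamma$. This form is also
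zero, by \eqref{large}. So $q$ maps to zero in $\OO_D/\OO_D^p$, by \eqref{nodal}.
Hence $\beta$ maps to zero in $H^1(\B(D,D))$, and $\xi=0$.

\step{Step 5. The class $a$ is orthogonal to $V\cap H^0(\omega)$.}
We differentiate the identity of Step 1. Put $\mathcal N=\OO(D)$. For sections
$e\neq0$ of $\mathcal N$ and $s$ of $\omega\otimes\mathcal N$ we have
$\car(s/e)=\car(e^{p-1}s)/e$. Denote the Frobenius twist of vector spaces by a
superscript $(p)$, so that $x\mapsto\car(x)^{(p)}$ is linear. The equation
\[\car(e^{p-1}s)^{(p)}=e^{(p)}w\qquad\text{in }H^0(\omega\otimes\mathcal N)^{(p)}\]
defines a closed subscheme $W$ of the affine space of triples
\[(e,s,w)\in H^0(\mathcal N)\times H^0(\omega\otimes\mathcal N)\times
H^0(\omega)^{(p)}.\]
If $e_0$ is the equation of $D$, then $(e_0,e_0\sigma,0)$ lies on $W$. Write a
tangent vector at this point as $(e_0\varphi,e_0\tau,w)$, with
$\varphi\in H^0(\OO(D))$ and $\tau\in H^0(\omega(D))$. After division by
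$e_0^{(p)}$, the differential of the equation is
\[(\varphi,\tau,w)\longmapsto\car(\tau-\sigma\varphi)^{(p)}-w
\ \in\ H^0(\omega(D))^{(p)}.\]
It is surjective by \eqref{image} and Step 4. So $W$ is smooth at this point.
Moreover the coordinate $w$ maps the tangent space of $W$ onto
$(V\cap H^0(\omega))^{(p)}$.

At nearby closed points of $W$ the divisor of $e$ is nodal, so the linear function
$\langle a^{(p)},w\rangle$ vanishes there by Step 1. Since $W$ is smooth, this
function vanishes on the tangent space too.

\step{Step 6. Conclusion.}
By Step 5, the linear form $a$ on $H^0(\omega)$ extends to a linear form on
$H^0(\omega(D))$ which kills $V$. By \eqref{orth} and the injectivity of $\partial$,
the class $\alpha$ comes from $H^1(\B(D,E))$. Since $E\geq2\Gamma$, the differential
maps $\B(D,E)$ into $\Omega^1_S(-\Gamma)$. Thus $d\alpha$ comes from
$H^1(\Omega^1_S(-\Gamma))=0$.
\end{proof}

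\subsection{The general case}

\begin{thm}\label{frob}
Let $Y$ be a smooth projective variety over $k$ such that $A_0(Y_{k(\Gamma)})=0$ for
every curve $\Gamma$. Then $H^0(Y,\Omega^1)=H^1(Y,\OO)=0$, and Frobenius is bijective
on $H^2(Y,\OO)$.
\end{thm}

\begin{proof}
A $1$-form which vanishes on all curves is zero. The group $H^1(Y,\OO)$ injects into
$H^1(\Gamma,\OO)$ when $\Gamma$ is a complete intersection of large degrees.
Proposition \ref{curves} thus gives the first two assertions. With Lemma
\ref{exact} it also gives $H^0(Y,\Q)=0$, so that
$d:H^1(Y,\B)\to H^1(Y,\Omega^1)$ is injective.

We may assume $\dim Y\geq2$. Suppose $\dim Y\geq3$, and let $Y'$ be a smooth
hypersurface section of large degree $n$. The cohomology of $\OO_Y(-n)$,
$\OO_Y(-2n)$ and $\Omega^1_Y(-n)$ vanishes in degrees at most $2$. The restriction and
conormal sequences then show that $H^1(Y',\OO)=H^0(Y',\Omega^1)=0$, and that
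$H^1(Y,\Omega^1)$ injects into $H^1(Y',\Omega^1)$. By induction we obtain a surface
$S\subset Y$ with these three properties.

Let $\alpha\in H^1(Y,\B)$. By Propositions \ref{curves} and \ref{surface}, $d\alpha$
vanishes on $S$. Hence $d\alpha=0$, and $\alpha=0$. So $H^1(Y,\B)=0$ and Frobenius is
injective on $H^2(Y,\OO)$. It is bijective because $k$ is perfect.
\end{proof}

\section{Specialization}

Until \S\ref{end}, $R$ is a complete discrete valuation ring of mixed characteristic
$(0,p)$, with uniformizer $\varpi$, algebraically closed residue field $k$ and
fraction field $K$. We assume given an isomorphism $\overline K\simeq\C$. The scheme
$X$ is smooth and projective over $R$, of relative dimension at least $3$, and
$X_{\overline K}$ is rationally connected.

\subsection{Zero-cycles}

\begin{prop}\label{spec}
For every curve $\Gamma$ over $k$ we have $A_0(X_{0,k(\Gamma)})=0$.
\end{prop}

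\begin{proof}
Fix $x_0\in X(R)$ and put $L=k(\Gamma)$. Since $\Gamma$ is arbitrary, it suffices to
prove $[x]=[x_0]$ in $\CH_0(X_{0,L})$ for every $x\in X_0(L)$.

Write $L$ as a finite separable extension of $k(t)$. Let $A$ be the unramified
extension, with residue field $L$, of the henselization of $R[t]_{(\varpi)}$. By
smoothness, $x$ lifts to $\widetilde x\in X(A)$. The fraction field of $A$ has
transcendence degree one over $K$. By Corollary \ref{zero} there is a finite
extension $R'$ of $R$ such that $[\widetilde x]=[x_0]$ over the fraction field of
$A\otimes_RR'$. This ring is a discrete valuation ring with residue field $L$, and we
conclude by specialization of cycles \cite[20.3]{Fu}.
\end{proof}

By Theorem \ref{frob}, it follows already that $H^0(X_0,\Omega^1)=0$.

\subsection{\'Etale gerbes}

\begin{prop}\label{etale}
We have $H^2_{\text{\rm \'et}}(X_0,\Z/p)=0$.
\end{prop}

\begin{proof}
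By proper base change, a class in this group is given by a $\Z/p$-gerbe $\G$ on $X$.
We must show that $\G$ is neutral, and we may replace $R$ by a finite extension.

\step{The gerbe is neutral on curves over $\overline K$.}
A map from such a curve extends to a proper flat model over some finite extension
$R'$. The group $H^2(\Z/p)$ of the model equals that of its special fibre. The latter
is zero by the Artin--Schreier sequence. So $\G_{\overline K}$ is as in situation
(II).

\step{The gerbe is neutral on $X_{\overline K}$.}
We check the hypothesis of Corollary \ref{gerbe}. Choose a stable curve of genus $g$
over $R$ whose special fibre is a chain of supersingular elliptic curves and whose
geometric generic fibre $\Gamma$ is smooth. Stable maps to $X$ of a given degree,
with stabilized domain identified with this curve, form a proper stack
$\mathcal Z_\beta$ over $R$ with finite diagonal \cite{AO}. At every point of its
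special fibre, the domain $C_0$ satisfies
\begin{equation}\label{acyclic}
H^1(C_0,\Z/p)=H^2(C_0,\Z/p)=0.
\end{equation}

A point $z\in\mathcal Z_\beta(\overline K)$ extends to a stable map over some $R'$.
By \eqref{acyclic} and proper base change, the pull-back of $\G$ to its domain has a
section, unique up to isomorphism. Let $c(z)$ be the class of this section on the
geometric generic fibre. By uniqueness, $c$ is compatible with attaching tails.

The map $c$ is continuous. To see this, take a finite surjection from a scheme $T$
onto $\mathcal Z_\beta$ \cite[2.7]{EHKV}, and let $\pi$ be the universal curve over
$T$. The sheaves $R^1\pi_*\Z/p$ and $R^2\pi_*\Z/p$ vanish on the special fibre. As
$T$ is proper over $R$, they have no cohomology on $T$. The fibrewise classes of
sections of $\G$ therefore form a torsor under $R^1\pi_*\Z/p$, and this torsor is
trivial. A global section of it induces $c$ at every $\overline K$-point. This proves
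continuity, since a finite surjection is a topological quotient map.

A point of $Z_\Gamma$ is a pair $(z,s)$, where $s$ is a class of sections. The
difference $s-c(z)$ defines an equivariant map $\Pi(\Gamma)\to H^1(\Gamma,\Z/p)$. So
the action is free, and Corollary \ref{gerbe} applies.

\step{The gerbe is neutral on $X$.}
We may now assume that $\G_K$ is neutral and that $\mu_p\subset K$. Let $j:X_K\to X$
be the inclusion, and put $\mathcal K=R^1j_*\mu_p$, an \'etale sheaf supported on
$X_0$. The sequence
\[H^1(X_K,\Z/p)\to H^0(X_0,\mathcal K)\to H^2(X,\Z/p)\to H^2(X_K,\Z/p)\]
is exact. It suffices to show that $K^\times\to H^0(X_0,\mathcal K)$ is surjective.

Filter $\mathcal K$ by the images $U^m$ of $1+\varpi^m\OO$, and let $e$ be the
ramification index of $R$. By Bloch and Kato \cite[1.4.1]{BK}, we have
$\mathcal K/U^1\simeq\Z/p\oplus\Omega^1_{\log}$, where the first factor is generated
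by $\varpi$, and $U^m=0$ for $m\geq ep/(p-1)$. For the remaining $m\geq1$, the map
$x\mapsto1+\varpi^mx$ identifies $U^m/U^{m+1}$ with $\OO$ if $p\nmid m$, and with $\B$
if $p\mid m$.

The sheaves $\Omega^1_{\log}$ and $\B$ embed in $\Omega^1_{X_0}$, so they have no
non-zero global sections. The global sections of $\Z/p$ and of $\OO$ come from
$K^\times$. We conclude by induction on the filtration.
\end{proof}

\subsection{The vanishing theorem}\label{end}

\begin{thm}\label{main}
Let $X$ be smooth and projective over a discrete valuation ring of mixed
characteristic, with rationally connected geometric generic fibre. Then its special
fibre $X_0$ satisfies
\[H^1(X_0,\OO)=H^2(X_0,\OO)=H^0(X_0,\Omega^1)=0.\]
\end{thm}

\begin{proof}
The statement is unaffected by extensions of the valuation ring, and by replacing $X$
with $X\times\PP^3$. The scheme $X$ descends to the valuation ring of a finitely
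generated subfield. Extend that ring to a complete discrete valuation ring with
countable algebraically closed residue field. The algebraic closure of its fraction
field is isomorphic to $\C$, so we are in the setting of this section.

By Proposition \ref{spec} and Theorem \ref{frob}, the groups $H^1(X_0,\OO)$ and
$H^0(X_0,\Omega^1)$ vanish, and Frobenius is bijective on $H^2(X_0,\OO)$. This space
is therefore spanned by its Frobenius-fixed vectors. By the Artin--Schreier sequence
these come from $H^2(X_0,\Z/p)$, which is zero by Proposition \ref{etale}.
\end{proof}

\section{Some applications}

\subsection{The Picard functor in families}

\begin{cor}\label{picard}
Let $S$ be an integral noetherian scheme with function field of characteristic zero.
Let $X\to S$ be smooth and projective, with rationally connected geometric generic
fibre. Then $\Pic_{X/S}$ is a disjoint union of finite \'etale $S$-schemes. In
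particular $\Pic^\tau_{X/S}=0$, and all specialization maps between Picard groups of
geometric fibres are isomorphisms.
\end{cor}

\begin{proof}
Every non-generic point of $S$ is the centre of a discrete valuation of the function
field. So $H^1(\OO)$ and $H^2(\OO)$ vanish on all fibres, by Theorem \ref{main} in
characteristic $p$ and by Hodge theory in characteristic zero. The functor is then
formally \'etale, by \cite[3.2.5]{Br} and base change.

It is represented by a disjoint union of proper $S$-schemes, because $X\to S$ is
smooth and projective \cite{Kl}. These are thus finite and \'etale. The Picard group of
the geometric generic fibre is torsion-free, since that fibre is simply connected.
\end{proof}

\begin{rem}
Let $\mathcal X$ be a proper flat tame algebraic stack over $S$ with coarse space
$X$, for example the gerbe of $n$-th roots of a line bundle. Its fibres have the same
groups $H^i(\OO)$ as those of $X$. So $\Pic_{\mathcal X/S}$, which is an algebraic
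space by \cite[3.4.1]{Br}, is also \'etale over $S$.
\end{rem}

\subsection{Some examples}

\begin{ex}[Fano varieties]
In a smooth family of Fano varieties over a base as in \ref{picard}, the pair
$(\Pic,\omega)$ is the same for all geometric fibres. In particular the index is
constant.

A smooth Fano variety in characteristic $p$ with $H^1(\OO)\neq0$ or $H^2(\OO)\neq0$
has no lifting, even a formal one, to a complete discrete valuation ring of
characteristic zero. Indeed, the anticanonical bundle would make the lifting
projective, with Fano generic fibre. This applies to the fourfold of \cite{WW}.
\end{ex}

\begin{ex}[Small dimension]\label{small}
In Theorem \ref{main} we have $\chi(\OO_{X_0})=1$. If $\dim X_0\leq3$, it follows
that $H^i(X_0,\OO)=0$ for all $i>0$. The same holds if $X_0$ is a Fano fourfold,
since then $H^4(X_0,\OO)=0$.
\end{ex}

\begin{ex}[Enriques surfaces]
Rational connectedness cannot be replaced by the condition
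$\CH_0(X_{\overline K})=\Z$. Enriques surfaces satisfy this condition, and some of
them have reductions in characteristic $2$ with $h^1(\OO)=h^2(\OO)=1$ \cite{Li}.
\end{ex}

\subsection{Numerically flat bundles}

The vanishing of $\Pic^\tau$ has an analogue in higher rank. A vector bundle is
\emph{numerically flat} if it and its dual are nef. On a smooth projective variety
such a bundle is semistable, has numerically trivial Chern classes, and is an iterated
extension of stable numerically flat bundles \cite[\S\S4--5]{La}.

\begin{prop}
In Theorem \ref{main}, every numerically flat bundle on the geometric special fibre
is trivial. In particular the Nori fundamental group scheme of this fibre is trivial.
\end{prop}

\begin{proof}
Descending the given bundle along with $X$, we reduce as before to the setting of
Section 3. Since $H^1(X_0,\OO)=0$, it suffices to treat a stable bundle $\mathcal E$.
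By \cite{MR} there is a complete intersection curve $\Gamma_0$, of genus at least
two, on which $\mathcal E$ is stable and has the same global sections as on $X_0$.
Lift it to a smooth relative curve $\Gamma\subset X$.

To a stable map $f$ to $X_0$ with stabilized domain $\Gamma_0$, associate the point
$[f^*\mathcal E|_{\Gamma_0}]$ of the moduli space of semistable bundles on
$\Gamma_0$. Attaching tails does not change this point. It is also constant in a
family over a curve $T$. Indeed, $f^*\mathcal E$ is trivial on rational trees, so it
descends to a numerically flat bundle on $\Gamma_0\times T$. By Riemann--Roch, the
ample theta bundle then has degree zero on $T$.

A connected component of the space of stable maps over $\overline K$ specializes into
a single connected component over $k$. So our invariant factors through
$\Pi(\Gamma_{\overline K})$, which is a point by Theorem \ref{point}. Hence the stable
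bundle $\mathcal E|_{\Gamma_0}$ is S-equivalent to a trivial bundle, and it must be
$\OO$. Thus $\mathcal E$ is a numerically trivial line bundle with a non-zero
section, and $\mathcal E=\OO$. Finally, essentially finite bundles are numerically
flat.
\end{proof}

\appendix
\section{Appendix: differential forms and curves}

The ground field $k$ is algebraically closed of characteristic $p$.

\subsection{Degrees}

On a curve $\Gamma$, the sum of residues identifies $H^1(\Gamma,\Q)$ with $k$.
Pull-back by a map of curves is multiplication by its degree. So a class
$\gamma\in H^1(Y,\Q)$ on a smooth projective variety has a \emph{degree} on every
one-cycle, computed on normalizations. This is compatible with push-forward of cycles.

\begin{lem}\label{degree}
The degree of $\gamma$ vanishes on cycles rationally equivalent to zero.
\end{lem}

\begin{proof}
By resolution of surfaces, we may assume that $Y$ is a surface and that the cycle is a
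principal divisor with smooth components. The wedge product of $\Q$ with closed
$1$-forms is well defined with values in $\Omega^2/d\Omega^1$. Moreover
$H^2(Y,\Omega^2/d\Omega^1)=k$. Thus $\gamma\cup c_1(\OO(D))\in k$ depends only on the
linear equivalence class of a divisor $D$, and is additive in $D$.

Let $D$ be smooth, with local equations $f_i$. By the Cartier isomorphism the residue
sequence
\[0\to\Omega^2/d\Omega^1\to\Omega^2(\log D)/d\Omega^1(\log D)\to\Q_D\to0\]
is exact, and its connecting map is compatible with traces. The cochain
$\gamma_{ij}\wedge\dlog f_j$ has, up to signs, residue $\gamma|_D$ and coboundary
$\gamma\cup c_1(\OO(D))$. So this cup product is the degree of $\gamma$ on $D$, up to
a fixed sign.
\end{proof}

\subsection{Exact forms}

\begin{lem}\label{exact}
On a smooth projective variety, a global section of $\Q$ which pulls back to zero on
every curve is zero.
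\end{lem}

\begin{proof}
Represent it by $\theta=\sum w_i\,dx_i$ in \'etale coordinates centred at a point.
Put $n=p^2-1$, and consider the algebraic arcs $(t,\varepsilon t^n,0,\dots,0)$ for
$\varepsilon\in k$. The pull-back of $\theta$ differs from its value for
$\varepsilon=0$ by
\[d\bigl(\varepsilon t^nw_2(t,0)\bigr)
+\varepsilon t^n(\partial_2w_1-\partial_1w_2)(t,0)\,dt+O(t^{2n-1})\,dt.\]
An exact form has no term in $t^n\,dt$. So $\partial_2w_1=\partial_1w_2$ at the
origin. Varying the point and the pair of coordinates gives $d\theta=0$. The form
$\car\theta$ is then defined and vanishes on all curves. It is therefore zero, and
$\theta$ is locally exact.
\end{proof}

\subsection{Logarithmic derivatives}

\begin{lem}\label{jets}
Let $\Sigma$ be an effective divisor on a curve $\Gamma\subset\PP^n$, and $h_0$ a
linear form which does not vanish on $\Sigma$. Let $h$ range over any dense open set
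of such linear forms. Then the forms $\dlog(h/h_0)$ span $\omega_\Gamma|_\Sigma$.
\end{lem}

\begin{proof}
A non-zero linear functional on $\omega_\Gamma|_\Sigma$ is given by polar parts $q_x$
at the points of $\Sigma$, not all zero. We must show that the rational function
\[\lambda(h)=\sum_x\Res_x\bigl(q_x\dlog(h/h_0)\bigr)\]
is non-zero. Choose $x$ with $q_x\neq0$. Choose $h'$ such that $u=h'/h_0$ is a
uniformizer at $x$ and a unit at the other points of $\Sigma$. Write
$q_x=\sum_{i>0}c_iu^{-i}$. Then $\lambda(h'-th_0)+\sum c_it^{-i}$ is regular at
$t=0$, so $\lambda$ has a pole.
\end{proof}

\end{document}
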